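\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand\M{\mathcal{M}}
\newcommand\HH{\mathcal{H}}
\newcommand\E{\mathcal{E}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\GL{GL_2^{+}(\mathbb{R})}
\DeclareMathOperator{\Res}{Res}

\title{Nonarithmetic affine invariant orbifolds in genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the nonarithmetic affine invariant orbifolds of genus three that are not closed orbits. They are the Prym eigenform loci, the loci of unramified double covers of genus two eigenforms, and one exceptional threefold in $\HH(1,1,1,1)$, defined over $\Q(\sqrt2)$.
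\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and results}

Let $\HH(k_1,\dots,k_n)$ be the stratum of translation surfaces $(X,\omega)$ whose zeros have orders $k_1,\dots,k_n$. The closures of the $\GL$-orbits in a stratum are linear in period coordinates \cite{EMM} and algebraic \cite{Fil2}. They are called affine invariant orbifolds. Wright attached to such an orbifold $\M$ a rank and a number field $k(\M)$ \cite{Wri1,Wri2}, and $\M$ is \emph{nonarithmetic} if $k(\M)\neq\Q$.

In genus two, orbit closures were classified by McMullen \cite{McM1}. In genus three, those of rank three are components of strata and hyperelliptic loci \cite{MW2}, and those of rank two were determined by Aulicino, Nguyen and Wright \cite{NW,ANW,AN1,AN2}. All of these are arithmetic. Arithmetic orbifolds of rank one are loci of torus covers. What remains is the nonarithmetic rank one case, where the main examples are McMullen's Prym eigenform loci $\Omega E_D$ \cite{McM2}.

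Apart from closed orbits, this case is understood when there are at most two zeros. Apisa's work \cite{Api} shows that there is no example in $\HH^{hyp}(2,2)$. Ygouf \cite{Ygo} proved that there is none in $\HH(3,1)$, and that the only ones in $\HH^{odd}(2,2)$ are the components of $\Omega E_D^{odd}(2,2)$. With three or four zeros, the theorem of Eskin, Filip and Wright \cite{EFW} places all but finitely many examples in a rank two locus, but it does not identify the exceptions. Examples in $\HH(1,1,1,1)$ that are saturated by the isoperiodic foliation are ruled out in \cite{CDF,Win,Yan}. We treat both remaining strata, with no hypothesis on the dimension or on the isoperiodic foliation.

\begin{theorem}\label{TA}
Let $\M\subset\HH(2,1,1)$ be a nonarithmetic affine invariant orbifold that is not a closed orbit. Then $\M$ is a component of $\Omega E_D(2,1,1)$ for some nonsquare $D$.
\end{theorem}

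\begin{theorem}\label{TB}
The nonarithmetic affine invariant orbifolds in $\HH(1,1,1,1)$ that are not closed orbits are the following, where $D$ is not a square:
\begin{enumerate}
\item the components of $\Omega E_D(1,1,1,1)$, of dimension four;
\item the components of the loci of unramified double covers of the genus two eigenforms in $\Omega E_D(1,1)$, of dimension three;
\item exactly one further orbifold $\E$, of dimension three. It lies in $\Omega E_8(1,1,1,1)$, and its isoperiodic deformation moves the four zeros with velocities $\pm1$ and $\pm(1+\sqrt2)$.
\end{enumerate}
\end{theorem}

The threefold $\E$ is obtained from dihedral covers of the sphere. This construction is due to Eskin, McMullen, Mukamel and Wright \cite{EMMW}, and we claim no priority for the example. The point of (3) is that there is no other exception. Since rank one orbifolds in $\HH(4)$ are closed orbits, Theorems \ref{TA} and \ref{TB} combine with the results above as follows.

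\begin{corollary}\label{TC}
The orbit of a translation surface of genus three is either closed, or dense in one of the following: a component of a stratum or of a hyperelliptic locus, one of the rank two loci of \cite{ANW,AN1,AN2}, a locus of torus covers, a component of a Prym eigenform locus, a locus of double covers of genus two eigenforms, or $\E$. In particular, an affine invariant orbifold of genus three with cubic field of definition is a closed orbit.
\end{corollary}

We do not classify the closed orbits (see \cite{BHM} for finiteness results) or count components. The proof is specific to genus three.

\subsection{Outline of the proof}

With more than two zeros, the isoperiodic directions tangent to $\M$ are unknown and may be irrational. Instead of going through cylinder diagrams as in \cite{Ygo}, we study the ways in which zeros can collide along an isoperiodic leaf. Near a collision, Filip's theorems \cite{Fil1,Fil2} become explicit equations on a rational function of small degree. When $\dim\M=3$, intersection theory on a compactification forces two kinds of collisions to occur. In the first kind a certain residue blows up. Solving the equations there shows that $k(\M)$ is quadratic and that the elliptic factor of the Jacobian varies along the leaves. That factor must then degenerate, and at this second kind of collision we find a Prym involution. Dimension four is reduced to dimension three by passing to the boundary.

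Residue pairings are used together with Filip's theorems by Yang \cite{Yan} to bound rank and rel. Degrees of eigenform bundles are used to force vanishing on Teichm\"uller curves in \cite{BHM}. Our few cylinder arguments follow \cite{Wri2,Api,Ygo}.

\subsection{Organisation of the paper}

Section \ref{framework} fixes notation and states the results of Filip and Wright that we use. Section \ref{toolkit} introduces collisions. In Section \ref{three} we show that orbifolds of dimension three consist of Prym eigenforms. Theorems \ref{TA} and \ref{TB} are proved in Sections \ref{H211} and \ref{H1111}, and $\E$ is constructed in Appendix \ref{exceptional}.

\section{Framework}\label{framework}

From now on $\M$ is a nonarithmetic affine invariant orbifold in $\HH(2,1,1)$ or $\HH(1,1,1,1)$ that is not a closed orbit. Orbifolds and components are understood to be irreducible. We work on a finite cover of the normalisation of $\M$ on which the set $\Sigma$ of zeros is labelled. Note that $|\Sigma|\geq3$. We write functions on $\Sigma$ as $4$-tuples, listing a double zero twice.

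Let $k=k(\M)$ and $d=[k:\Q]$. The product of $d$ and the rank is at most $3$ \cite{Wri1}, so $\M$ has rank one and $d\in\{2,3\}$. Let $T\subset H^1(X,\Sigma;\C)$ be the tangent space, and let $R\subset\C^\Sigma/\C$ be its intersection with the kernel of the map to $H^1(X;\C)$. Both are defined over $k$, and $\dim\M=2+\dim R$. A vector $v\in R$ defines a \emph{rel deformation}, which moves each zero $z$ with velocity $v(z)$. Let $\sigma$ be an embedding of $k$ other than the identity. If $d=3$, let $\nu$ be the remaining one.

\begin{thm}[{Filip, \cite[Theorem 7.3]{Fil1} and \cite[Theorem 4.2]{Fil2}}]\label{filip}
The field $k$ is totally real. There is an orthogonal splitting $H^1(X;\R)=V_1\oplus V_2\oplus V_3$ into variations of Hodge structure of rank two, where $V_1=\langle\mathrm{Re}\,\omega,\mathrm{Im}\,\omega\rangle$ and $V_2=V_1^\sigma$. If $d=3$ then $V_3=V_1^\nu$, and if $d=2$ then $V_3$ is rational. Let $\eta$ and $\xi$ be holomorphic forms spanning $V_2^{1,0}$ and $V_3^{1,0}$. Then the relative class of $\eta$ lies in $T^\sigma$. If $d=3$, the relative class of $\xi$ lies in $T^\nu$.
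\end{thm}

When $d=3$, every statement about $(\eta,\sigma)$ also applies to $(\xi,\nu)$.

A genus three surface is a \emph{Prym form} if it has a holomorphic involution $\lambda$ with four fixed points such that $\lambda^*\omega=-\omega$. Suppose an open subset of $\M$ consists of Prym forms. The anti-invariant cohomology is rational of dimension four and contains $V_1$, so it equals $V_1\oplus V_2$. Hence $d=2$, the form $\xi$ is $\lambda$-invariant, and $\M\subset\Omega E_D$ for a nonsquare $D$. The loci $\Omega E_D(2,1,1)$ and $\Omega E_D(1,1,1,1)$ have dimension three and four. Their rel deformations are the $\lambda$-anti-invariant functions on $\Sigma$.

\begin{prop}[Wright \cite{Wri2}]\label{wright}
Let $X\in\M$ be horizontally periodic. The circumferences of its horizontal cylinders are not all commensurable. The smallest rational subspace containing the vector of their moduli has dimension at most $1+\dim R$.
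\end{prop}

For the second assertion, the twists in this subspace are tangent to $\M$ and have isotropic image in $V_1$. Compare \cite[Section 3.2]{Ygo}.

\section{Preparation of a toolkit}\label{toolkit}

\subsection{Residues}

For $u\in\C^\Sigma/\C$ and holomorphic forms $\alpha,\alpha^*$, put
\[
Q_u(\alpha,\alpha^*)=\sum_{z\in\Sigma}u(z)\Res_z\frac{\alpha\alpha^*}{\omega}.
\]
Up to a universal constant, $Q_u$ is the derivative of the period matrix along the rel deformation $u$ (Rauch's formula; see \cite{McM4}). The splitting of Theorem \ref{filip} is flat, so
\begin{equation}\label{RM}
Q_v(\eta,\xi)=0\qquad\text{for all }v\in R.
\end{equation}

\begin{lem}\label{nopole}
Let $v\in\C^\Sigma$ represent a nonzero element of $R$, and let $\alpha\in\{\eta,\xi\}$. At a generic point of $\M$, the function $\alpha/\omega$ has a pole at some zero $z$ with $v(z)\neq0$.
\end{lem}

\begin{proof}
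Suppose not, and let $X_t$ be the rel deformation along $v$. Then $Q_v(\alpha,\cdot)=0$, so we can normalise $\alpha$ to have constant periods. Write $\alpha=f(\zeta,t)\,d\zeta$ in flat coordinates $\zeta$. Near a zero $z$, the form $\partial_tf\,d\zeta$ has a primitive equal to $-v(z)f$ plus a holomorphic function. This form is therefore holomorphic. It has no periods, so it vanishes.

Thus the field $\C(f,\partial_\zeta f)$ is the function field of a curve $Y$ independent of $t$. The forms $\omega=df/\partial_\zeta f$ and $\alpha=f\omega$ are pulled back from fixed forms on $Y$, which must be holomorphic. So $Y$ has genus at least two, and $X_t\to Y$ is an isomorphism or an unramified double cover. Hence $(X_t,\omega_t)$ is constant, a contradiction.
\end{proof}

\begin{cor}\label{indicator}
The space $R$ does not contain the indicator function of a simple zero.
\end{cor}

\begin{proof}
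Otherwise \eqref{RM} says that $\eta$ or $\xi$ vanishes at that zero, contrary to Lemma \ref{nopole}.
\end{proof}

\subsection{Collisions}

\begin{dfn}
A \emph{collision} is a family $X_t\in\M$, parametrised by a root of $t$ in a punctured disc, with relative periods $[\omega_0]+tv$ for a real vector $v\in R$, in which some saddle connections shrink to zero as $t\to0$. We require the periods of these saddle connections to be proportional as linear forms on $T$. This is automatic if $\dim R=1$.
\end{dfn}

On a neighbourhood of $\Sigma$ and of the shrinking saddle connections, $\omega_t$ has a primitive equal to $tv$ on $\Sigma$. This gives the following description, as in \cite{EMZ}. There is a translation surface $(X_0,\omega_0)$, possibly disconnected, with marked \emph{gluing points} $p$ of cone angle $2\pi\kappa_p$. There is also a compact Riemann surface $Z$, possibly disconnected, with a meromorphic function $\beta$ having one pole of order $\kappa_p$ for each $p$. The zeros of $d\beta$ are the points of $\Sigma$, and
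\[
\beta(z)=v(z)\qquad(z\in\Sigma).
\]
One obtains $X_t$ by removing from $X_0$ a disc of small fixed radius $r$ around each $p$, and inserting $U_t=\{|t\beta|\leq r\}$ with the form $t\,d\beta$. A zero that does not collide gives a \emph{trivial} component, with $\beta=x^{\kappa_p}+v(z)$. We freely add constants to $v$ and rescale $\beta$. The critical values of $\beta$ always lie on a real line.

The curves $X_t$ converge to the nodal curve $X_0\cup Z$. The splitting of the Hodge bundle extends, so $\omega,\eta,\xi$ can be normalised to converge to a basis $\omega_0,\eta_0,\xi_0$ of its stable forms. We do this by fixing the period of each form on a real class dual to its $V_j$. The three forms then have constant periods on a Lagrangian subspace.

\begin{lem}\label{limit}
In a collision, the following hold.
\begin{enumerate}
\item The form $\eta$ has a primitive $w$ on $U_t$. The form $\eta_0$ is holomorphic on $X_0$ and zero on $Z$. The total genus of $X_0$ is at least $d$.
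\item There is a scalar $\ell(t)$ such that $w(z)-w(z^*)=\ell(t)\,(v^\sigma(z)-v^\sigma(z^*))$ whenever $z,z^*\in\Sigma$ lie on the same component of $Z$. Here $v$ is scaled so that these differences lie in $k$.
\item Let $\kappa$ be the largest order of a pole on a component $Z_1$ of $Z$. Up to additive constants, $t^{-1/\kappa}w$ converges to a meromorphic function $\gamma$ on $Z_1$. Its poles are simple, and are those poles of $\beta$ for which $\kappa_p=\kappa$ and $\eta_0(p)\neq0$. On $\Sigma\cap Z_1$, it is an affine function of $v^\sigma$, possibly constant.
\end{enumerate}
\end{lem}

\begin{proof}
The space $V_1$ vanishes on the closed curves of $U_t$, hence so do its conjugates. This gives (1). The image of $T$ in $H^1(U_t,\Sigma)$ is the line spanned by $v$, so the image of $T^\sigma$ is spanned by $v^\sigma$. Now (2) follows from Theorem \ref{filip}.

On the neck at $p$, expand $w$ as a Laurent series in $y=(t\beta)^{1/\kappa_p}$. Its principal part at the corresponding pole of $\beta$ is
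\begin{equation}\label{principal}
\sum_{n\geq1}a_n(t)\,t^{n/\kappa_p}\beta^{n/\kappa_p},
\end{equation}
where $\sum a_n(t)y^n$ converges to a primitive of $\eta_0$ near $p$. By Cauchy's formula, a function on $Z_1$ depends continuously on its principal parts, up to a constant. Together with (2), this gives (3).
\end{proof}

A \emph{slit} is a component of $Z$ on which $\beta=m+\theta(x+x^{-1})/2$. Its zeros are $x=\pm1$, with velocities $m\pm\theta$. We call $m$ its centre, and write $p_+,p_-$ for the points glued to $x=\infty,0$. Near a slit, $X_t$ is the double cover of a disc given by $\sqrt{\zeta^2-t^2\theta^2}$. If a form $\alpha$ has no period around the slit, its primitive is $w_e(\zeta)+w_o(\zeta)\sqrt{\zeta^2-t^2\theta^2}$ with $w_e,w_o$ holomorphic. For two such forms, a direct computation gives
\begin{equation}\label{slitexact}
\Res_{\zeta=\pm t\theta}\frac{\alpha\alpha^*}{\omega}=\pm t\theta\,(w_ow_o^*)(\pm t\theta),
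\qquad
\lim_{t\to0}w_o(\zeta)=\frac1{2\zeta}\Big(\int_{p_+}^{p_++\zeta}\alpha_0-\int_{p_-}^{p_-+\zeta}\alpha_0\Big).
\end{equation}
Put $f_\pm=(\eta_0/\omega_0)(p_\pm)$, so that $\gamma=\theta(f_+x+f_-x^{-1})/2$. At the two zeros of the slit we obtain
\begin{equation}\label{slit}
\Res\frac{\eta^2}{\omega}=\pm\frac{t\theta}4(f_+-f_-)^2+o(t),
\qquad
\Res\frac{\eta\xi}{\omega}\longrightarrow\frac{f_+-f_-}2\quad\text{if }\xi_0=\frac{dx}x .
\end{equation}

\subsection{Collisions with a smooth limit}

Suppose that $X_0$ is connected of genus three. Then $\beta$ is a polynomial on each component of $Z$. All nontrivial components have the same degree $\kappa=\max\kappa_p\in\{3,4,5\}$. Put $s=t^{1/\kappa}$. At each $p$ with $\kappa_p=\kappa$, rescaling the variable gives a coordinate $x$ on a fixed disc in which $\omega_t=d\beta_s$, where
\[
\beta_s(x)=s^\kappa\beta(x/s)=x^\kappa+as^2x^{\kappa-2}+bs^3x^{\kappa-3}+cs^4x^{\kappa-4}+\cdots.
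\]
For $\alpha\in\{\eta,\xi\}$ write $\alpha_0=A(x)\,dx$ and $\alpha_0(p)=A(0)$.

\begin{lem}\label{smooth}
With this notation, the following hold.
\begin{enumerate}
\item We have $\alpha=(A(x)+O(s^2))\,dx$.
\item Consider the function on $\Sigma$ equal to $\eta_0(p)\,x(z)$ at the zeros $z$ colliding at $p$, and to $0$ at the zeros that do not collide. It lies in $R^\sigma+O(s^2)$.
\item Suppose that $X_0$ lies in $\HH(4)$ or $\HH(2,2)$ and that $\alpha_0$ vanishes at every zero of $\omega_0$. Then the absolute periods of $\alpha$ change by $O(s^3)$. Near every $p$, its primitive changes by $as^2A(x)/(\kappa x)+O(s^3)$, up to a constant independent of $p$.
\item Suppose $\kappa\geq4$, and write $\alpha\alpha^*=(\sum n_jx^j)\,dx^2$ on $X_t$. Then
\[
\kappa\,t\,Q_v(\alpha,\alpha^*)=\frac{2a}\kappa s^2n_0+\frac{3b}\kappa s^3n_1+\Big(\frac{4c}\kappa-\frac{2(\kappa-2)a^2}{\kappa^2}\Big)s^4n_2+O(s^\kappa).
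\]
\end{enumerate}
\end{lem}

\begin{proof}
The gluing makes sense for arbitrary small lower coefficients of the polynomials. The resulting smooth curve and its normalised forms depend holomorphically on these coefficients, which are $O(s^2)$. This proves (1). It also shows that the absolute periods of $\eta$, and its integrals between the centres of the discs, change by $O(s^2)$. The change of its relative class lies in $T^\sigma$, which gives (2).

For (3), let $w$ be a multivalued primitive of $\alpha$, and differentiate with respect to the coefficient of $x^{\kappa-2}$ at one point $p$. Near $p$, the derivative at a fixed flat coordinate equals the derivative at fixed $x$ minus $A(x)/(\kappa x)$. It is thus holomorphic everywhere. It has no periods on a Lagrangian subspace, so it is constant. The other coefficients are $O(s^3)$.

For (4), the function $\beta_s-tv(z)$ vanishes at $z$ to higher order than $\omega$. So the zeros colliding at $p$ contribute $\frac1{2\pi i}\oint\beta_s\,\alpha\alpha^*/d\beta_s$ to $tQ_v$. Expanding $\beta_s/\beta_s'$ at infinity gives the formula. A remaining zero contributes $O(t)$.
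\end{proof}

\subsection{Existence of collisions}

Assume that $\dim R=1$, and let $v\in k^\Sigma$ span $R$. We say that $\alpha\in\{\eta,\xi\}$ \emph{varies} if $Q_v(\alpha,\alpha)$ is not identically zero on $\M$. At least one of $\eta,\xi$ varies. Otherwise the period matrix would be constant along rel, and so would $(X,\omega)$ by the Torelli theorem.

A \emph{Veech collision} is one for which the stabiliser in $SL_2(\R)$ of $X_0$, with its gluing points, is a lattice. A collision \emph{has a loop} if $X_0\cup Z$ has a nonseparating node.

\begin{prop}\label{existence}
Assume that $\dim R=1$.
\begin{enumerate}
\item If $d=2$ and $\xi$ varies, there is a Veech collision with a loop.
\item Suppose that $\eta$ varies, and let $u\in\C^\Sigma$. If $Q_u(\eta,\eta)$ stays bounded in every Veech collision, then it vanishes identically on $\M$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ be a smooth finite cover of $\M/\C^*$ carrying the universal family. Choose a smooth projective compactification $\bar S$, with simple normal crossing boundary, over which the family extends stably. The Hodge bundle on $\bar S$ splits as $L_1\oplus L_2\oplus L_3$. Let $\tau_j$ be the period map of $V_j$, with values in the upper half-plane. The $L_j$ are nef, and their intersection numbers are computed by their curvature forms \cite{Kol}. These forms are proportional to the pullbacks of the hyperbolic area form by the $\tau_j$. The local fibres of $\tau_1$ are the rel leaves. Therefore $L_1^2=0$. Also $L_1\cdot L_2>0$ if $\eta$ varies, and $L_1\cdot L_3>0$ if $\xi$ varies.

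We claim that a boundary curve $C$ with $L_1\cdot C>0$ gives Veech collisions. If $V_1$ had nontrivial monodromy around $C$, or if $\tau_1$ extended to a constant on $C$, then $L_1|_C$ would be flat and of degree zero. So at a generic point of $C$, the level set of $\tau_1$ is a transverse disc. On it $\omega$ has constant absolute periods and converges to a form without poles. Its relative periods converge, so they are of the form $[\omega_0]+tv$. The surfaces leave the stratum as $t\to0$. Along a straight rel path this happens only when a saddle connection shrinks \cite{McM4,BSW}, so the disc is a collision.

The limits $X_0$ at nearby points of $C$ have periods in the plane $\langle\mathrm{Re}\,\omega_0,\mathrm{Im}\,\omega_0\rangle$, so they lie in one $\GL$-orbit. Thus $\tau_1$ defines a nonconstant holomorphic map from a Zariski open subset of $C$ to $\mathbb H/\Gamma$, where $\Gamma$ is the stabiliser of the marked surface $X_0$. Hence $\Gamma$ is a lattice, which proves the claim.

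In (1), the class $12L_3$ is represented by a divisor supported where the elliptic factor $V_3$ degenerates. One of its components has $L_1\cdot C>0$, and gives a collision with a loop.

In (2), $Q_u(\eta,\eta)$ is a rational section of $L_1\otimes L_2^{-2}$ that is regular on $S$. If it is nonzero, its divisor meets $L_1$ in $-2L_1\cdot L_2<0$. It then has a pole along a boundary curve with $L_1\cdot C>0$, contrary to the assumption.
\end{proof}

In a Veech collision, Lemma \ref{limit}(1) leaves three possibilities for $X_0$.
\begin{itemize}
\item It is connected of genus three.
\item It is a nonarithmetic Veech surface of genus two. The gluing points are periodic, so they are zeros or Weierstrass points, by \cite[Theorems 5.1 and 5.2]{Mol} and \cite{McM3}. The forms $\omega_0$ and $\eta_0$ have no common zero.
\item One of its components is a torus. Then the lattice is arithmetic, so each component is a torus cover and its tautological plane is rational. Hence $\eta_0=\mu_j\omega_0$ on the $j$-th component, and the $\mu_j$ are not all equal. The components have the same periodic directions, and gluing points on one torus differ by torsion.
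\end{itemize}

\section{Orbifolds of dimension three}\label{three}

In this section $\dim R=1$, and all collisions are Veech collisions.

\subsection{Collisions with a loop}

\begin{prop}\label{loop}
Suppose there is a collision with a loop. Then $\M$ consists of Prym eigenforms and $\eta$ varies. Moreover:
\begin{enumerate}
\item If $X_0\in\HH(2)$, the component of $Z$ glued to its zero is trivial.
\item If $\M\subset\HH(1,1,1,1)$, if $v=(1,-1,1,-1)$, and if the four residues of $\eta^2/\omega$ have equal absolute values on $\M$, then $\M$ consists of unramified double covers of genus two surfaces.
\end{enumerate}
\end{prop}

\begin{proof}
Here $d=2$, the total genus of $X_0$ is two, and every component of $Z$ is rational. We normalise $\xi_0$ to have residues $\pm1$ at the nodes of the loop. The Poincar\'e dual of a vanishing cycle of the loop lies in $V_3$. So $V_3$ restricts to a real line on the complement of this cycle, and all the periods of $\xi$ on that complement are imaginary and constant. In particular, $\xi_0$ is preserved by any involution of $X_0$ that fixes its poles.

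The $\GL$-orbits of the surfaces $X_t$ fill an open subset of $\M$. It is thus enough to find the required involutions on $X_t$.

\medskip\noindent\textbf{Case 1: $X_0$ has genus two.}
Exactly one component of $Z$ has two poles. Place them at $\infty$ and $0$, with orders $\kappa\geq\kappa^*$, so that $\xi_0=dx/x$. Suppose first that $\kappa\geq2$. Any other component of $Z$ is then trivial, and the leading term of \eqref{RM} is
\[
I:=\sum_{z}\Res_z\frac{\beta\gamma'}{x\beta'}\,dx=0.
\]
We compute $I$ from the residues at $0$ and $\infty$, omitting the constant term of $\beta$.

If $(\kappa,\kappa^*)=(2,1)$, then $\beta=x^2+ax+c/x$, $\gamma=x$ and $I=a/4$. So $a=0$, and the critical values form an equilateral triangle. This is impossible.

If $(\kappa,\kappa^*)=(3,1)$, then $\beta=x^3+ax^2+bx+c/x$, $\gamma=x$ and $I=a/9$. So $\beta$ is odd. After rescaling, its critical points are $\pm1,\pm y$ with $y\notin\{0,\pm1\}$. Lemma \ref{limit}(3) gives $v=(1,-1,\theta,-\theta)$ with $\theta^\sigma=y$. We compute
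\[
\theta=\frac{\beta(y)}{\beta(1)}=\frac{y(y^2+3)}{3y^2+1},\qquad\text{that is,}\qquad\frac{\theta-1}{\theta+1}=\Big(\frac{y-1}{y+1}\Big)^3.
\]
Conjugating, we see that the real number $(y-1)/(y+1)$ equals its ninth power. This contradicts $y\notin\{0,\pm1\}$.

If $(\kappa,\kappa^*)=(2,2)$, then $\beta=x^2+ax+b/x+1/x^2$ and $\gamma=x+e/x$. The residues of $\eta^2/\omega$ sum to zero, which gives $e^2=-1$. We find $I=(a-eb)/4$, so $a=eb$. The involution $x\mapsto e/x$ now negates $\beta$ and preserves $\gamma$. On $\Sigma$, the even function $\gamma$ is an affine function of the odd function $v^\sigma$, so it is constant. This is impossible, as $\gamma$ has degree two and $|\Sigma|\geq3$.

So the component is a slit, glued to two Weierstrass points $p_\pm$. Since $\eta_0/\omega_0$ is the hyperelliptic map, $f_+\neq f_-$. On the slit, Lemma \ref{limit} gives $\ell(t)=O(t)$. If two zeros collided at a double zero of $X_0$, it would give $|\ell(t)|\asymp|t|^{1/3}$. Hence the other components of $Z$ are trivial, which proves (1).

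By \eqref{slit}, the residues of $\eta\xi/\omega$ at the two zeros of the slit have the same nonzero limit. If $X_0$ has two zeros, the limits there are also equal, because $\eta_0\xi_0/\omega_0$ is invariant under the hyperelliptic involution. All the residues sum to zero. So \eqref{RM} says that the centre of the slit is the mean of $v$ on the other zeros, and we may take both to be $0$. The hyperelliptic involution then extends to $X_t$, by $x\mapsto-x$ on the slit. Its fixed points are the four other Weierstrass points, so $X_t$ is a Prym form.

If $v$ is nonzero at the zeros of $X_0$, then $Q_v(\eta,\eta)$ has a nonzero limit. Otherwise it is nonzero by \eqref{slit}. So $\eta$ varies. The hypothesis of (2) fails in this case: the residues tend to zero on the slit, but not at the simple zeros of $X_0$.

\medskip\noindent\textbf{Case 2: $X_0$ consists of two tori $T_1,T_2$.}
Then $Z$ is either a sphere with three simple poles or a union of two slits. In the first situation, glue $\pm1$ to $T_1$ and $\infty$ to $T_2$. Then $\xi_0=2dx/(x^2-1)$, and $\gamma-\mu_1\beta=cx$ with $c\neq0$ because $\mu_1\neq\mu_2$. Taking the residue at infinity shows that $Q_v(\eta,\xi)=Q_v(\eta-\mu_1\omega,\xi)$ tends to $2c$. This contradicts \eqref{RM}. So $Z$ consists of two slits, at least one of which joins $T_1$ to $T_2$.

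Make any periodic direction of the tori horizontal, and let $c_1,c_2$ be the lengths of their closed leaves. For real $t$ these are the only circumferences on $X_t$, so $c_1/c_2\notin\Q$ by Proposition \ref{wright}. For small $t\in i\R_{>0}$, each horizontal cylinder of $X_t$ has a fixed circumference $c$ and a height $h+\delta|t|$. By Proposition \ref{wright} applied to a generic such $t$, the vectors $(h/c)$ and $(\delta/c)$ span a rational plane. Consequently:
\begin{itemize}
\item[$(*)$] If a rational linear form vanishes on $(\delta/c)$ but not on $(h/c)$, then the numbers $\delta/c$ are all commensurable.
\end{itemize}

\smallskip\noindent\textbf{Case 2a: both slits join $T_1$ to $T_2$.}
By \eqref{slit}, the residues of $\eta\xi/\omega$ tend to a nonzero multiple of $(1,1,-1,-1)$. So the slits have the same centre, and we may write $v=(1,-1,\theta,-\theta)$ with $\theta\geq1$. By \eqref{slit}, $\eta$ varies.

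Suppose that the gluing points on $T_1$ do not differ by $2$-torsion. In some periodic direction they cut $T_1$ into two cylinders of different heights. Both have $\delta=-(\theta+1)$, so $(*)$ applies. A cylinder of $T_2$ cannot have the same $\delta$, since $c_1/c_2\notin\Q$. So $\theta>1$, and the gluing points of $T_2$ lie on one leaf. There are then cylinders with
\[
(c,\delta)=(c_1,-\theta-1),\qquad(c_2,-2\theta),\qquad(c_1+c_2,\theta-1),
\]
the last one passing through the longer slit only. By $(*)$, the number $\theta-1$ is a positive rational combination of $\theta+1$ and $\theta$. Hence $\theta\in\Q$, and then $c_1/c_2\in\Q$, a contradiction.

The same holds for $T_2$. So each torus has a half-turn fixing both gluing points, and these extend to a Prym involution of $X_t$. If $\theta=1$, the translations exchanging the gluing points extend to a fixed point free involution of $X_t$ preserving $\omega$.

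\smallskip\noindent\textbf{Case 2b: one slit joins $p\in T_1$ to $T_2$, and the other joins $p_+,p_-\in T_1$.}
Write $v=(1,-1,m+\theta,m-\theta)$ with $\theta>0$. Suppose that $p,p_+,p_-$ lie on three different leaves in some periodic direction. The cylinder through the second slit has $(c,h,\delta)=(2c_1,0,2\theta)$. The cylinder between the leaves of $p_+$ and $p_-$ has $c=c_1$, $h>0$ and $\delta=-2\theta$. So $(*)$ applies. But there are also cylinders with $(c,\delta)=(c_1+c_2,2)$ and $(c_2,-2)$, which contradicts $c_1/c_2\notin\Q$.

Thus in each periodic direction two of the three points share a leaf. Two points whose difference has order $N$ share a leaf for a set of primitive vectors of density $1/|\mathbb P^1(\Z/N)|$. This density is at most $1/3$, with equality only for $N=2$. So all three differences have order two, and a half-turn of $T_1$ fixes $p,p_+,p_-$. If $m=0$, it combines with a half-turn of $T_2$ to give a Prym involution of $X_t$, and $\eta$ varies by \eqref{slit}.

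To see that $m=0$, give the slits independent half-lengths $t_1,t_2$, and translate $p_\pm$ by $u$. This is a family of stable curves, holomorphic in $(t_1^2,t_2^2,u)$. Extend $\xi$ to it by fixing its periods on the vanishing cycle of the loop and on one cycle of each torus. Let $F$ be its period on a second cycle of $T_2$. The form $\xi_0$ vanishes on $T_2$, since it is holomorphic there with imaginary periods. Hence $F=0$ along the collision, and also when $t_1=0$. When $u=0$ we have $F=0$ as well, because the form is invariant under the Prym involution and $H_1(T_2)$ is anti-invariant.

By Rauch's formula and \eqref{slitexact}, the derivative $\partial F/\partial(t_1^2)$ at $t_1=t_2=0$ is a nonzero multiple of $(\xi_0/\omega_0)(p-u)$. On $T_1$ the invariant form $\xi_0$ has two zeros, namely $p$ and the fourth fixed point of the half-turn. So its zero at $p$ is simple, and $F$ is $t_1^2u$ times a unit. Along the collision $u=mt$, and therefore $m=0$.

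Finally, the hypothesis of (2) fails in Case 2b, by \eqref{slit}. It thus forces Case 2a with $\theta=1$, which proves (2).
\end{proof}

\subsection{Collisions in $\HH(4)$}

\begin{prop}\label{H4}
Suppose there is a collision with $X_0\in\HH(4)$, and let $p$ be the zero of $\omega_0$. Then $d=2$ and $\xi$ varies. If $\xi_0$ has odd order at $p$, then $\beta$ is odd up to a constant. After rescaling, its critical points are $\pm1,\pm y$, and $v=(1,-1,\theta,-\theta)$, where
\[
\theta^\sigma=y,\qquad\theta=\varphi(y):=\frac{y^3(5-y^2)}{5y^2-1}.
\]
\end{prop}

\begin{proof}
Write $\beta=x^5+ax^3+bx^2+cx$, with critical points $x_1,\dots,x_4$ of sum zero. Call $\eta$, and also $\xi$ if $d=3$, a conjugate form. Suppose a conjugate form does not vanish at $p$. Then $\gamma=x$ in Lemma \ref{limit}(3), so the $x_i$ lie on a real line through $0$. Thus $\sum x_i^2\neq0$, that is, $a\neq0$.

The $s^2$ term of \eqref{RM} in Lemma \ref{smooth}(4) gives $a\,\eta_0(p)\,\xi_0(p)=0$. So at least one of $\eta_0,\xi_0$ vanishes at $p$. Only one does, because the canonical system has no base point. Call the vanishing form $\alpha^*$ and the other $\alpha$. The function $\alpha_0^*/\omega_0$ has degree at least two, so $\alpha_0^*$ has order one or two at $p$.

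\medskip\noindent\textbf{Order one.}
The $s^3$ term of \eqref{RM} gives $b=0$. So $\beta$ is odd, and its critical points are $\pm1,\pm y$ with $y\neq\pm1$. On $Z$, the rescaled primitive of $\alpha^*$ tends to $x^2$, which is even and nonconstant on $\Sigma$. Since $v$ is odd, Lemma \ref{limit}(2) shows that $\alpha^*$ is not a conjugate form. So $d=2$, $\alpha=\eta$ and $\alpha^*=\xi$.

Lemma \ref{limit}(3) gives $\theta^\sigma=y$, and $\theta=\beta(y)/\beta(1)=\varphi(y)$. The $s^4$ term of $tQ_v(\xi,\xi)$ is a nonzero multiple of
\[
\tfrac45c-\tfrac6{25}a^2=-\tfrac23(y^4-4y^2+1).
\]
This polynomial is irreducible over $\Q$, and $y$ has degree at most two. So $\xi$ varies.

\medskip\noindent\textbf{Order two.}
By Lemma \ref{smooth}(3), after scaling, $\alpha^*=(x^2+as^2/5+\cdots)\,dx$, where the omitted terms have degree at least three in $(x,s)$. The $s^4$ term of \eqref{RM} gives $c=a^2/5$. If $a=0$, three critical values form an equilateral triangle, which is impossible. So we may rescale to $a=-5$, and then
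\[
\beta'/5=P:=x^4-3x^2+ex+1,\qquad e=2b/5.
\]
If $\alpha$ is not a conjugate form, then $d=2$ and $\alpha=\xi$. In this case $\xi$ varies because $a\neq0$.

Assume now that $\alpha$ is a conjugate form. The $x_i$ lie on a real line through $0$ and $\sum x_i^2=6$, so they are real, and so is $e$. On $Z$, the rescaled form $\alpha^*$ tends to $(x^2-1)\,dx$. The leading term of $Q_v(\alpha^*,\alpha^*)$ is therefore a nonzero multiple of
\[
\sum_z\Res_z\frac{\beta\,(x^2-1)^2}{P}\,dx=-2-\tfrac32e^2\neq0.
\]
So both forms vary, and it remains to exclude $d=3$.

On the roots of $P$ we have $x^3-3x=-e-1/x$. If $d=3$, Lemma \ref{limit}(2) thus shows that $(x_i)$ and $(1/x_i)$ are affine images of the two conjugates of $v$. For a centred quartic $x^4+q_2x^2+q_3x+q_4$, the equation $q_4=q_2^2/9$ is a condition on the roots that is invariant under affine maps and under Galois conjugation. It holds for $(x_i)$, hence for $(1/x_i)$. For the latter it reads
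\[
1-\tfrac3{16}e^2-\tfrac3{256}e^4=\big(1+\tfrac18e^2\big)^2,
\]
so $e=0$. Then $\beta=x^5-5x^3+5x$ has four distinct critical points but only two critical values. This is impossible, since $(x_i)$ is an affine image of a conjugate of $v$.
\end{proof}

\subsection{Critical collisions}

A collision is \emph{critical} if some residue of $\eta^2/\omega$ is unbounded.

\begin{lem}\label{critical}
In a critical collision, $X_0$ is connected of genus three. Either $X_0\in\HH(4)$, or $\kappa=3$ and $\eta_0(p)\neq0$ at a point $p$ where two simple zeros collide.
\end{lem}

\begin{proof}
The residues are bounded on trivial components. By Lemma \ref{limit}(3), they are $O(|t|^{2/\kappa-1})$ on a component whose poles have order at most $\kappa$. So some nontrivial component has a pole of order at least three.

If $X_0$ has a torus component, the other component is then in $\HH(2)$, and $\eta_0$ vanishes at its zero. The family is holomorphic in $t^{1/3}$, so $a_1(t)=O(t^{1/3})$ in \eqref{principal}. Thus $w=O(t^{2/3})$ up to a constant, and the residues are bounded.

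If $X_0$ is connected of genus two, it lies in $\HH(2)$. There is no loop, by Proposition \ref{loop}(1). So $Z$ has an elliptic component with a single pole, necessarily of order three. Then $\gamma$ has a single simple pole on an elliptic curve, which is absurd.

Hence $X_0$ is connected of genus three. Suppose $\kappa\leq4$. Near a point with $\eta_0(p)=0$, the residues are $O(s^{4-\kappa})$ by Lemma \ref{smooth}(1), so they are bounded. It remains to exclude $\kappa=4$ with $\eta_0(p)\neq0$. As in Proposition \ref{H4}, we get $a\neq0$ and $\xi_0(p)=0$. This zero is simple, since no surface in $\HH(3,1)$ is hyperelliptic. The $s^3$ term of \eqref{RM} then gives $b=0$. So two distinct critical points of $\beta$ have the same critical value. This contradicts Lemma \ref{limit}(3) with $\gamma=x$.
\end{proof}

\begin{prop}\label{pairs}
Suppose that $\eta$ varies and that no collision has its limit in $\HH(4)$. Then $d=2$ and $\xi$ varies. If moreover $\M\subset\HH(1,1,1,1)$ consists of Prym forms, then the hypotheses of Proposition \ref{loop}(2) hold.
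\end{prop}

\begin{proof}
Normalise $v$ so that its four entries sum to zero. By Proposition \ref{existence}(2) with $u=v$, there is a critical collision. In any such collision we can label the zeros so that $z_1,z_2$ collide at a point $p_1$ with $A_1:=\eta_0(p_1)\neq0$. Near $p_1$ we have $\omega=3(x^2-s_1^2)\,dx$, with $z_1,z_2$ at $x=\pm s_1$. If $z_3,z_4$ collide or form a double zero, define $p_2,A_2,s_2$ in the same way. Otherwise put $s_2=0$. By Lemma \ref{smooth}(2), after scaling $v$,
\begin{equation}\label{theta}
v=(1,-1,\theta,-\theta),\qquad A_2s_2=\theta^\sigma A_1s_1,\qquad s_2^3=\theta s_1^3 .
\end{equation}

The residues of $\eta^2/\omega$ at a colliding pair are $\pm A_j^2/(6s_j)+O(1)$. So, up to a bounded error, the vector of residues is a multiple of the function $(v^\sigma)^2/v$, which we take to be $0$ where $v=0$. The line spanned by this function does not depend on the collision. Apply Proposition \ref{existence}(2) to every $u$ annihilating it. We obtain, on all of $\M$,
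\begin{equation}\label{ratios}
\big(\Res_z\eta^2/\omega\big)_{z\in\Sigma}\in\C\cdot(v^\sigma)^2/v .
\end{equation}
The multiple is generically nonzero, since $\eta$ varies.

\medskip\noindent\textbf{The case $\theta=0$.}
Let $h=\xi/\eta$. Equations \eqref{RM} and \eqref{ratios} give $h(z_1)=-h(z_2)$, and this value is generically nonzero by Lemma \ref{nopole}. So the residues of $\xi^2/\omega$ at $z_1,z_2$ are opposite and nonzero, and $\xi$ varies. The residues of $\eta\xi/\omega$ at $z_1,z_2$ are equal and nonzero. In $\HH(1,1,1,1)$ this contradicts the residue theorem, because $\eta$ vanishes at $z_3$ and $z_4$ by \eqref{ratios}.

So $\M\subset\HH(2,1,1)$. At the double zero write $\omega=x^2dx$, $\eta=(a_0+a_1x+\cdots)\,dx$ and $\xi=(b_0+b_1x+\cdots)\,dx$. The residue theorem gives $a_0a_1=b_0b_1=0$ and $a_0b_1+a_1b_0\neq0$. Hence one of $\eta,\xi$ vanishes at the double zero. If $d=2$ we are done. If $d=3$, we may exchange the two forms, since both vary. We can thus assume that $\xi$ vanishes at the double zero, and we choose a critical collision for $\eta$.

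\medskip

In all the remaining cases $X_0\in\HH(2,2)$. For forms $\alpha=A\,dx$ and $\alpha^*=A^*dx$ on $X_t$, we have
\begin{equation}\label{Qpairs}
Q_v(\alpha,\alpha^*)=\frac1{6s_1^3}\sum_{j=1,2}s_j^2\big((AA^*)(s_j)+(AA^*)(-s_j)\big).
\end{equation}
Put $B_j=\xi_0(p_j)$. Then \eqref{RM} and \eqref{theta} give $B_1s_1+\theta^\sigma B_2s_2=0$. So either $\theta B_1B_2\neq0$, or $B_1=B_2=0$.

\medskip\noindent\textbf{The case $\theta B_1B_2\neq0$.}
By \eqref{Qpairs}, $Q_v(\xi,\xi)\sim B_1^2\big(1+(\theta^\sigma)^{-2}\big)/(3s_1)$, so $\xi$ varies. If $d=3$, Lemma \ref{smooth}(2) for $\xi$ gives $B_2s_2=\theta^\nu B_1s_1$. Hence $\theta^\sigma\theta^\nu=-1$. Then $-\theta$ equals the norm of $\theta$, so $\theta$ is rational and $\theta^2=-1$. This is absurd, so $d=2$.

\medskip\noindent\textbf{The case $B_1=B_2=0$.}
The function $\xi_0/\omega_0$ has degree two, with simple poles at $p_1$ and $p_2$. So $X_0$ has a hyperelliptic involution exchanging these points. Choose the coordinates so that it takes $x$ at $p_1$ to $-x$ at $p_2$. Then $A_2=A_1$, and $\xi_0=(C_jx+\cdots)\,dx$ with $C_2=-C_1\neq0$. Now \eqref{theta} gives $s_2=\theta^\sigma s_1$ and $\theta=(\theta^\sigma)^3$. So the real number $\theta$ has Weil height zero, and $\theta\in\{0,\pm1\}$.

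By \eqref{Qpairs}, $Q_v(\xi,\xi)\sim C_1^2(1+\theta^4)s_1/3$, so $\xi$ varies. By Lemma \ref{smooth}(3), the value of the primitive of $\xi$ at $\pm s_j$ differs from its limit by $-C_js_j^2/2+O(s^3)$. The relative class of $\xi$ therefore changes, to leading order, by a nonzero multiple of $(1,1,-\theta^2,-\theta^2)$. This vector is not a multiple of $v$ modulo constants, and $v$ is rational. So $d\neq3$, by Theorem \ref{filip}.

\medskip

Finally, suppose that $\M\subset\HH(1,1,1,1)$ consists of Prym forms. We have seen that $\theta\neq0$. If $\theta\neq\pm1$, then $\lambda$ exchanges $z_1$ with $z_2$ and $z_3$ with $z_4$, because it negates $v$. In the limit it fixes $p_1$ and $p_2$, so the invariant form $\xi_0$ vanishes there. The last case then gives $\theta=\pm1$, a contradiction. So $\theta=\pm1$, and \eqref{ratios} completes the proof.
\end{proof}

\begin{thm}\label{prym}
If $\dim\M=3$, then $\M$ consists of Prym eigenforms, $\eta$ varies, and there is a collision with a loop.
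\end{thm}

\begin{proof}
One of $\eta,\xi$ varies, and if $d=3$ we may assume it is $\eta$. If $\eta$ varies, Propositions \ref{H4} and \ref{pairs} show that $d=2$ and that $\xi$ varies. So these two facts hold in every case. We conclude by Propositions \ref{existence}(1) and \ref{loop}.
\end{proof}

\section{The stratum $\HH(2,1,1)$}\label{H211}

\begin{proof}[Proof of Theorem \ref{TA}]
Corollary \ref{indicator} gives $\dim R=1$. By Theorem \ref{prym}, $\M$ lies in $\Omega E_D(2,1,1)$ for a nonsquare $D$. Both have dimension three.
\end{proof}

\section{The stratum $\HH(1,1,1,1)$}\label{H1111}

By Corollary \ref{indicator}, $\M$ has dimension three or four.

\subsection{Dimension three}

\begin{prop}\label{unique}
At most one $\M\subset\HH(1,1,1,1)$ of dimension three has a Veech collision with limit in $\HH(4)$. It lies in $\Omega E_8(1,1,1,1)$.
\end{prop}

\begin{proof}
We determine $\beta$ up to scaling, and then the orbit of $X_0$. These data determine the family $X_t$ up to $\GL$, and hence $\M$.

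By Theorem \ref{prym}, $X_0$ is a Prym eigenform of nonsquare discriminant. Its involution fixes the zero $p$, so $\xi_0$ has odd order there. By Proposition \ref{H4}, the critical points of $\beta$ are $\pm1,\pm y$, where $y\notin\{0,\pm1\}$ and $\varphi$ exchanges $y$ with its conjugate $\theta$.

For a nonarchimedean absolute value, $|x|<1$ implies $|\varphi(x)|\leq|x|^3$. One checks that $\varphi$ commutes with $x\mapsto1/x$ and with $x\mapsto(x-1)/(x+1)$. So every periodic point of $\varphi$ other than $0$ and $\infty$ is an algebraic unit, and this applies to both $y$ and $(y-1)/(y+1)$. If $y$ has trace $t_0$ and norm $n_0=\pm1$, it follows that
\[
n_0-t_0+1=\pm(n_0+t_0+1).
\]
We have $t_0\neq0$ because $y^2\neq\pm1$, so $n_0=-1$. Thus $\varphi(y)=-1/y$, which reads $(y^2+1)(y^4-6y^2+1)=0$. Hence $y=\pm1\pm\sqrt2$. The four choices give the same set $\{\pm1,\pm y\}$ up to scaling, so $\beta$ is determined.

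In the coordinate of Lemma \ref{smooth}, the Prym involution is $x\mapsto-x$. So $\eta$ has an odd primitive $w$, and Lemma \ref{limit}(2) gives $w(sy)=y\,w(s)$. Since $y^3\neq y$, comparing the terms of order $s^3$ shows:
\begin{itemize}
\item[$(**)$] In the coordinate $x$ with $\omega_0=d(x^5)$, the primitive of $\eta_0$ has no $x^3$ term.
\end{itemize}
The group $\GL$ maps collisions to collisions. So $(**)$ holds on the whole Teichm\"uller curve of $X_0$, and by continuity at its cusps.

A periodic direction of $X_0$ has at most three cylinders, and their circumferences are not all commensurable. At most one cylinder is invariant, since an invariant cylinder contains two of the three fixed points other than $p$. So there is one invariant cylinder, of circumference $c_1$, and two exchanged cylinders, of circumference $c_2$. The stable curve at the cusp is rational. Choose a coordinate $u$ on its normalisation in which $p=0$ and $\lambda(u)=-u$. Then
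\[
\omega_0=c_1\,d\log\frac{1+au}{1-au}+c_2\,d\log\frac{(1+b_1u)(1+b_2u)}{(1-b_1u)(1-b_2u)}=2\sum_{n\text{ odd}}m_nu^{n-1}du,
\]
where $a\neq0$ and $m_n=c_1a^n+c_2(b_1^n+b_2^n)$. The zero has order four, so $m_1=m_3=0$ and $m_5\neq0$. Scale $u$ so that $b_1+b_2=1$, and put $q=b_1b_2$. We get
\[
a=-c_2/c_1,\qquad a^2=1-3q,\qquad m_5=c_2\,q(1-4q),\qquad m_7=(2-5q)\,m_5.
\]
So $x$ is proportional to $u+\frac{2-5q}7u^3+\cdots$. Modulo $\omega_0$, the anti-invariant form $\eta_0$ is proportional to $d\log\frac{1+au}{1-au}$, whose primitive is proportional to $u+\frac{a^2}3u^3+\cdots$. Hence $(**)$ says that $7(1-3q)=3(2-5q)$. This gives $q=1/6$ and $c_1=\sqrt2\,c_2$.

Lanneau and Nguyen sort these decompositions into Models $A+$, $A-$ and $B$, for which $c_1<c_2$, $c_1>2c_2$ and $c_2<c_1<2c_2$ respectively. They prove that, up to $\GL$, exactly one Prym eigenform in $\HH(4)$ has no decomposition in Model $A+$ or $A-$, and that its discriminant is $8$ \cite[Proposition 4.7]{LN}. Every decomposition of $X_0$ is in Model $B$, so $X_0$ is that surface.
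\end{proof}

\subsection{Dimension four}

\begin{prop}\label{four}
If $\dim\M=4$, then $\M$ is a component of $\Omega E_D(1,1,1,1)$.
\end{prop}

\begin{proof}
The space $R$ is defined by one equation $\sum r_iv_i=0$ with $\sum r_i=0$. By Corollary \ref{indicator}, no $r_i$ is zero. So each linear form $v_i-v_j$ is nonzero on $R$. Two of them can be proportional only for complementary pairs of indices, and in that case $r_i+r_j=0$.

Call $X\in\M$ generic if parallel saddle connections on $X$ have proportional periods on $T$. On a generic surface, take a saddle connection from $z_i$ to $z_j\neq z_i$, and shrink it by a rel deformation in its own direction. This gives a collision. Every parallel saddle connection either joins the two other zeros, or is a \emph{twin}, going from $z_i$ to $z_j$ with the same holonomy. As the zeros are simple, there is at most one twin. The component of $Z$ containing $z_i,z_j$ is a slit if there is a twin, and carries a cubic polynomial otherwise.

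\medskip\noindent\textbf{Step 1: some such collision has a cubic component.}
Suppose instead that twins always exist. Take a collision in which $z_3,z_4$ lie on a slit, glued at $p_\pm$. Take a shortest segment in $X_0$ from $\{p_+,p_-\}$ to the set of other gluing points, say from $p_+$ to $q_+$. On a generic $X_t$ it gives a saddle connection from $\{z_3,z_4\}$ to $\{z_1,z_2\}$. Its twin leaves on the other side of the slit. By minimality, the twin converges to a segment from $p_-$ to a gluing point $q_-$. The two twins form a closed curve annihilated by $V_1$, and hence by $V_2$. So each of $\omega_0,\eta_0$ has the same integral on the two segments.

If $z_1,z_2$ do not collide, then $q_+=q_-$ and $X_0$ is connected of genus two. Abel's theorem makes $p_+-p_-$ a principal divisor, which is absurd. Otherwise $q_\pm$ are the gluing points of a second slit. Then $X_0$ is a union of tori, each containing one of the two segments. The equality of the integrals makes $\eta_0$ a multiple of $\omega_0$, which is also absurd.

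\medskip\noindent\textbf{Step 2: this collision has no slit.}
Suppose that $z_1,z_2$ lie on a cubic component, glued at $p$, and that $z_3,z_4$ lie on a slit. Then $r_3+r_4=0$, so $(0,0,1,1)\in R$. The slit gives $\ell(t)=O(t)$, so $\eta_0(p)=0$ by Lemma \ref{limit}. Hence $X_0$ is not a connected surface of genus two. It is the union of a surface $Y\in\HH(2)$ containing $p_+$ and a torus containing $p_-$. The ratio $\eta_0/\omega_0$ is constant on each, with different values.

Apply \eqref{RM} to $(0,0,1,1)$ and use \eqref{slitexact}, with $w_o,w_o^*$ attached to $\eta,\xi$. In the limit we get $(w_ow_o^*)'(0)=0$, where $w_o$ is a nonzero constant. So $d(\xi_0/\omega_0)$ vanishes at $p_+$. The vector $(0,0,1,1)$ moves $p_+$ freely on $Y$, so $\xi_0/\omega_0$ is constant on $Y$. This is impossible, because $\omega_0,\eta_0,\xi_0$ span the holomorphic forms on $X_0$.

\medskip\noindent\textbf{Step 3: the Prym involution.}
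We now know that $X_0$ lies in $\HH(2,1,1)$ or $\HH(2,2)$. The limits of the nearby collisions fill an open subset of an affine invariant orbifold $\mathcal N$, whose tangent space is the hyperplane of $T$ on which the shrinking periods vanish \cite{MW1}. This orbifold is nonarithmetic of dimension three. By Theorem \ref{TA} and \cite{Api,Ygo}, it is a component of $\Omega E_D(2,1,1)$ or of $\Omega E_D^{odd}(2,2)$.

In the first case, let $z_1,z_2$ collide at $p$. The involution fixes $p$, so $\xi_0(p)=0$, and therefore $\eta_0(p)\neq0$. By Lemma \ref{smooth}(2), the rational vector $(1,-1,0,0)$ lies in $R^\sigma$, hence in $R$. So an open subset of $\M$ is obtained from surfaces of $\mathcal N$ by inserting the odd polynomial $x^3-3s^2x$ at $p$ and leaving the other zeros in place. The Prym involution extends to these surfaces.

In the second case, the involution exchanges the zeros $p_1,p_2$. Choose coordinates in which it is $x\mapsto-x$, and use the notation $s_j,A_j,B_j$ of Proposition \ref{pairs}. Then $A_2=A_1$ and $B_2=-B_1$. These numbers are nonzero, since otherwise $X_0$ would lie in $\HH^{hyp}(2,2)$. The leading term of \eqref{RM} gives $A_1B_1(s_1^2-s_2^2)=0$. So the same odd polynomial is inserted at both points, up to constants that we may take to be opposite. The involution again extends to $X_t$, and this holds for all nearby collisions.

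In both cases $\M\subset\Omega E_D(1,1,1,1)$, and the dimensions agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
The loci in (1) and (2) are nonarithmetic affine invariant orbifolds \cite{McM1,McM2}. If $\dim\M=4$, Proposition \ref{four} gives (1). Suppose that $\dim\M=3$ and that no Veech collision has its limit in $\HH(4)$. By Theorem \ref{prym} and Propositions \ref{pairs} and \ref{loop}(2), $\M$ consists of unramified double covers. The quotients are genus two eigenforms, and comparing dimensions gives (2).

By Proposition \ref{unique}, at most one orbifold remains, and it lies in $\Omega E_8(1,1,1,1)$. The threefold $\E$ of Proposition \ref{construction} below is not of type (2), because its rel direction is irrational. So it is that orbifold.
\end{proof}

\appendix

\section{The exceptional threefold}\label{exceptional}

We follow the method of dihedral forms of \cite{MMW,EMMW}.

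\begin{prop}\label{construction}
There is an affine invariant orbifold $\E\subset\HH(1,1,1,1)$ of dimension three, with field $\Q(\sqrt2)$ and rel direction $(1,-1,1+\sqrt2,-1-\sqrt2)$.
\end{prop}

\begin{proof}
For a generic linear polynomial $A=ax+b$, let $C$ be the genus two curve
\[
y^2=xf(x),\qquad f=(x-1)^4+xA^2.
\]
Let $\iota$ be its hyperelliptic involution, and let $W,W^*$ be the points over $x=\infty,0$. The function $A+y/x$ has divisor $4q-3W-W^*$, where $x(q)=1$. So $L=\mathcal O(q-W)$ satisfies $L^4=\mathcal O(W^*-W)$ and has order $8$.

Let $Y\to C$ be the associated unramified cyclic cover, of genus $9$, with deck generator $\rho$. The lifts of $\iota$ are the eight reflections of a dihedral group of order $16$. The double cover $Y/\langle\rho^2\rangle\to C$ is given by $\sqrt x$. Hence the reflections of one conjugacy class have their fixed points over $W$ and $W^*$, and those of the other class have theirs over the roots of $f$. A reflection $J$ of the second class has $32/4=8$ fixed points. So $X=Y/J$ has genus three.

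The space $H^0(C,K\otimes L)$ is a line. It corresponds to an eigenform $\alpha$ of $\rho$, and we may assume that the eigenvalue is $e^{i\pi/4}$. The divisor of $\alpha$ is the preimage of $W+q$. The nonzero form $\omega=\alpha+J^*\alpha$ descends to $X$. It vanishes on the set $\tilde W$ of eight points over $W$, on which $J$ acts freely. So $(X,\omega)\in\HH(1,1,1,1)$.

The relative class of $\omega$ lies in the $J$-invariant part $T$ of the $\sqrt2$-eigenspace of $\rho+\rho^{-1}$ on $H^1(Y,\tilde W)$. This space is defined over $\Q(\sqrt2)$ and has dimension $-\chi(C,W)=3$. Its rel part is spanned by the function $j\mapsto\cos\frac{(2j+1)\pi}8$ on $\tilde W\simeq\Z/8$, which gives the stated direction. A three-dimensional algebraic family with periods in such subspaces has an affine invariant orbifold as its closure \cite[Theorem 5.1]{MMW}. Since we can also scale $\omega$, it remains to prove that $(a,b)\mapsto X$ is generically an immersion.

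Let $\alpha_3$ be the eigenform corresponding to $H^0(C,K\otimes L^3)$. Its divisor is the preimage of $W^*+\iota q$. Put $\eta=\alpha_3+J^*\alpha_3$. The pushforwards of $\omega^2$ and $\eta^2$ to the sphere are nonzero multiples of $\alpha J^*\alpha$ and $\alpha_3J^*\alpha_3$, that is, of
\[
(x-1)\,dx^2/y^2\qquad\text{and}\qquad x(x-1)\,dx^2/y^2.
\]
A variation $\dot A$ that leaves $X$ unchanged to first order annihilates both. So there are constants $c_0,c_1$ such that it moves each root $e$ of $f$ with velocity $e\big(c_0/(e-1)+c_1\big)$. This velocity also equals $-2eA(e)\dot A(e)/f'(e)$. Comparing roots and leading coefficients, we get
\[
2(x-1)A\dot A+\big(c_0+c_1(x-1)\big)f'=4c_1f.
\]
Evaluating at the root of $A$ gives $c_0=0$. Evaluating at $x=1$ then gives $c_1=0$. Hence $\dot A=0$.
\end{proof}

\end{document}
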